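# A local–global principle for Blanchfield forms and the topological slice genus of torus knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sizes and signatures of the hermitian matrices over $\mathbb Z[t^{\pm1}]$ that present the Blanchfield pairing of a given knot. This yields formulas, and an algorithm, for the algebraic unknotting number and the $\mathbb Z$-slice genus of every knot. As a consequence, the topological slice genus of every torus knot equals its Levine–Tristram signature bound, and is asymptotically half of its smooth slice genus.

## 1. Introduction

Let $K\subset S^3$ be a knot and $\Lambda=\mathbb Z[t^{\pm1}]$. Write $H$ for the Alexander module and $\mathrm{Bl}$ for the Blanchfield pairing. Write $\Delta$ for the symmetric Alexander polynomial with $\Delta(1)=1$, and $\sigma_\omega,\eta_\omega$ for the Levine–Tristram signature and nullity at $\omega\in S^1$. Sign conventions are those of [BF1].

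The *algebraic unknotting number* $u_a(K)$ is the least number of crossing changes that turn $K$ into a knot with Alexander polynomial one. The *topological slice genus* $g_{\rm top}(K)$ is the least genus of a locally flat oriented surface in $B^4$ bounded by $K$. Requiring the complement to have fundamental group $\mathbb Z$ gives the *$\mathbb Z$-slice genus* $g_{\mathbb Z}(K)$. If $\hat\sigma(K)=\max\{|\sigma_\omega|:\Delta(\omega)\ne0\}$, then (see [Po])
$$\hat\sigma/2\le g_{\rm top}\le g_{\mathbb Z}.$$

### Previous results

A hermitian matrix $A$ over $\Lambda$ *presents* $\mathrm{Bl}$ if $\mathrm{Bl}$ is isometric to the pairing $\bar a^TA^{-1}b$ on $\operatorname{coker}A$. The *inertia* of a complex hermitian matrix is the pair of its numbers of positive and negative eigenvalues. Let $I_{r,s}$ be the diagonal form with $r$ entries $1$ and $s$ entries $-1$. We use the following three results.

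* **(K1)** (Borodzik–Friedl [BF1, Theorem 1.1], [BF2, Theorem 5.1].) The knot $K$ can be turned into a knot with Alexander polynomial one by $s$ positive and $r$ negative crossing changes if and only if $\mathrm{Bl}$ has a presentation $B$ with $B(1)$ congruent over $\mathbb Z$ to $I_{r,s}$.
* **(K2)** (Feller–Lewark [FL, Theorem 1.1].) We have $g_{\mathbb Z}(K)\le g$ if and only if $\mathrm{Bl}$ has a presentation $B$ with $B(1)$ of inertia $(g,g)$.
* **(K3)** [BF1, Proposition 2.1, Lemma 3.2] Presentations exist. If $A$ is one and $A(1)$ has inertia $(r,s)$, then $A(\omega)$ has inertia
$$\Big(r-\tfrac12(\eta_\omega-\sigma_\omega),\ s-\tfrac12(\eta_\omega+\sigma_\omega)\Big).$$

These results leave open which sizes and inertias occur. Size one is a norm equation, going back to Fogel [Fo]. Borodzik and Politarczyk [BP] recently gave an algorithm deciding whether $u_a=1$. For larger sizes, [BF1] and [FL] give obstructions from the double branched cover.

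For torus knots, let $\ell$ be the limit of $g_{\rm top}(T_{p,q})/g(T_{p,q})$ as $p,q\to\infty$. Here $g(T_{p,q})=(p-1)(q-1)/2$ is the Seifert genus, which equals the smooth slice genus. Baader, Feller, Lewark and Liechti [BFLL] proved $1/2\le\ell<3/4$, and McCoy [Mc] proved $\ell\le2/3$. Baader, Banfield and Lewark [BBL] proved $\ell\le14/27$. They also proved $g_{\rm top}=\hat\sigma/2$ for 3-strand torus knots, showed that the error is at most one on 4 and 6 strands, and suggested equality for all torus knots. Equality fails for some positive 3-braid knots [Ya].

### New results

Define the nonnegative integers
$$\mu_\pm=\tfrac12\max_{\omega\in S^1}(\eta_\omega\pm\sigma_\omega),\qquad \mu=\mu_++\mu_-,\qquad m_0=\max_{\mathfrak m}\dim_{\Lambda/\mathfrak m}H/\mathfrak mH,$$
where $\mathfrak m$ ranges over the maximal ideals of $\Lambda$. Thus $m_0$ is at most the Nakanishi index. Let $\mathcal F_k$ be the $k$-th Fitting ideal of $H$. Then $\mathcal F_0=(\Delta)$, and $\mathcal F_k=\Lambda$ exactly when $k\ge m_0$.

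For $n\ge1$ define a hermitian form $\varphi_n$ on $\bigwedge^nH$, with values in $\Lambda/\mathcal F_{n-1}$, by
$$\varphi_n(a_1\wedge\dots\wedge a_n,\ b_1\wedge\dots\wedge b_n)=\Delta\cdot\det(c_{ij}),$$
where $c_{ij}\in\mathbb Q(t)$ is any lift of $\mathrm{Bl}(a_i,b_j)$. Lemma 2.1 shows that this is well defined. We say that $\varphi_n$ *represents* $\varepsilon$ if $\varphi_n(\zeta,\zeta)=\varepsilon$ for some $\zeta$. This is automatic for $n>m_0$, when the target is the zero ring.

**Theorem A.** *Let $r,s\ge0$ and $n=r+s\ge1$. The following are equivalent.*

(a) *$K$ can be turned into a knot with Alexander polynomial one by $s$ positive and $r$ negative crossing changes.*

(b) *$\mathrm{Bl}$ is presented by a hermitian $n\times n$ matrix $B$ with $B(1)$ of inertia $(r,s)$.*

(c) *$s\ge\mu_+$, $r\ge\mu_-$, and $\varphi_n$ represents $(-1)^s$.*

The equivalence of (b) and (c) is an analogue, over the two-dimensional ring $\Lambda$, of Nikulin's existence theorem for integral lattices with given discriminant form [Ni].

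**Theorem B.** *Suppose $\Delta\ne1$.*

1. *If $\mu>m_0$, then $u_a(K)=\mu$. If $\mu\le m_0$, then $u_a(K)=m_0$ when $\varphi_{m_0}$ represents $(-1)^s$ for some $s$ with $\mu_+\le s\le m_0-\mu_-$, and $u_a(K)=m_0+1$ otherwise.*
2. *Let $g=\max(\mu_+,\mu_-,\lceil m_0/2\rceil)$. Then $g_{\mathbb Z}(K)=g$, unless $2g=m_0$ and $\varphi_{m_0}$ does not represent $(-1)^g$. In that case $g_{\mathbb Z}(K)=g+1$.*
3. *There is an algorithm that computes $u_a(K)$ and $g_{\mathbb Z}(K)$ from a Seifert matrix.*

**Theorem C.** *If the roots of $\Delta$ on $S^1$ are simple and $\hat\sigma(K)>m_0$, then $g_{\rm top}(K)=g_{\mathbb Z}(K)=\hat\sigma(K)/2$. In particular, for all coprime $p,q\ge2$,*
$$g_{\rm top}(T_{p,q})=\tfrac12\hat\sigma(T_{p,q})=\tfrac14pq+O(p+q),$$
*and $\ell=1/2$.*

We also answer Questions 1 and 3 of [BF1] (numbered as in the arXiv version of March 2012). By (a)⇔(b), the diagonalizability condition in their definition of $n(K)=u_a(K)$ can be dropped. In Section 8 we show that $u_a$ is not invariant under mutation.

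The proof of Theorem A shrinks a large presentation two rows at a time. Each step needs an isotropic vector that behaves well along the curve $\Delta=0$. We find isotropic vectors locally (Section 3), over $\mathbb Q(t)$ (Section 4), and along the curve (Section 5). We then combine the last two (Section 6).

## 2. Lattices and reduction

Put
$$x=t+t^{-1},\quad R=\mathbb Z[x],\quad F=\mathbb Q(x),\quad E=\mathbb Q(t),\quad \delta=t-t^{-1},\quad D=\delta^2=x^2-4.$$
The ring $\Lambda$ is free of rank two over its fixed ring $R$. Write $\operatorname{Tr}f=f+\bar f$, $\operatorname{Nm}f=f\bar f$, and $z=2-x=\operatorname{Nm}(1-t)$. The notation $f(\pm1)$ means evaluation at $t=\pm1$.

A *lattice* is a module $M=\Lambda^N$ with a hermitian form $h(v,w)=\bar w^TAv$ such that $\det A(1)=\pm1$. We write $\det A=\pm\Delta$ with $\Delta\in R$ and $\Delta(1)=1$. Setting $t=1$ gives a unimodular $\mathbb Z$-lattice $M(1)$.

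Let $M^\#=\{v\in M\otimes E:h(v,M)\subset\Lambda\}$. The *linking form* of $M$ is the $E/\Lambda$-valued form that $h$ induces on $M^\#/M$. Up to the order of the arguments, it is the pairing presented by $A$.

The function $q(v)=h(v,v)$ is a quadratic form of rank $2N$ over $R$, with polar form $\langle v,w\rangle=\operatorname{Tr}h(v,w)$. For an $R$-algebra $R'$, a subscript $R'$ denotes $\otimes_RR'$. A vector $w\in M_{R'}$ is *isotropic* if $q(w)=0$, and *regular* if $h(M_{R'},w)=\Lambda_{R'}$. A *hyperbolic pair* consists of isotropic vectors $e_1,e_2$ with $h(e_1,e_2)=1$. Its span is an orthogonal summand.

Extend $h$ to exterior powers by determinants. Let $I_3$ be the ideal generated by the $3\times3$ minors of $A$. Consider two conditions on $M$.

* **(I)** For every $\omega\in S^1$, the matrix $A(\omega)$ has a positive and a negative eigenvalue.
* **(II)** There is $\xi\in\bigwedge^2M$ with $h(\xi,\xi)\equiv-1\pmod{I_3}$.

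**Lemma 2.1.** *The form $\varphi_n$ is well defined and takes values in $\mathcal F_n/\mathcal F_{n-1}$. Suppose it represents $\varepsilon=\pm1$. Then any presentation $A$ of $\mathrm{Bl}$ of size $n+2$ with $\det A=-\varepsilon\Delta$ satisfies (II).*

*Proof.* Let $A$ be a presentation of size $N$. Its minors of size $N-k$ generate $\mathcal F_k$. For index sets $I,J$ of equal size, Jacobi's identity says
$$\det A\cdot\det(A^{-1})_{I,J}=\epsilon_I\epsilon_J\det A_{J^c,I^c},\qquad \epsilon_I=(-1)^{\sum_{i\in I}i}.\tag{1}$$
Hence $\Delta$ times any $k\times k$ minor of a matrix $(h(v_i,w_j))$ with $v_i,w_j\in M^\#$ lies in $\mathcal F_k$. Adding a matrix over $\Lambda$ to such an $n\times n$ matrix changes its determinant by a $\Lambda$-linear combination of minors of size less than $n$. This proves the first assertion.

For the second, note that $I_3=\mathcal F_{n-1}$. Choose $\zeta\in\bigwedge^nM^\#$ with $\Delta h(\zeta,\zeta)\equiv\varepsilon \pmod{I_3}$, and let $\zeta_I$ be its coordinates in the dual basis. Define $\xi\in\bigwedge^2M$ by $\xi_{I^c}=\epsilon_I\bar\zeta_I$. By (1), $h(\xi,\xi)=\det A\cdot h(\zeta,\zeta)\equiv-1$. ∎

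**Lemma 2.2.** *Let $e\in M$ be nonzero, isotropic, and regular modulo $\Delta$. Then there is a lattice $L$ of rank $N-2$ with the same linking form as $M$, such that $L(1)$ and $M(1)$ have the same signature. If $e(1)$ is primitive, then $L(1)\cong e(1)^\perp/\mathbb Ze(1)$.*

*Proof.* Let $W=e^\perp/Ee$, formed in $M\otimes E$. Let $L_0$ be the image of $M\cap e^\perp$ in $W$, and put $L=L_0^{\#\#}$. From $L_0\subset L_0^\#$ we get $L\subset L^\#$. The dual of a finitely generated $\Lambda$-module is free [BF2, Lemma 2.1], so $L$ is free.

The ideal $h(M,e)$ contains an element congruent to $1$ modulo $\Delta$. Let $f\in R$ be its norm. After inverting $f$, there is $y$ with $h(y,e)=1$. The span of $e,y$ is unimodular and splits off, and its complement maps isometrically onto $L_0[1/f]=L[1/f]$.

Let $\mathfrak p$ be a height one prime of $R$ not containing $\Delta$. Then $M_{\mathfrak p}$ is unimodular over the principal ideal domain $\Lambda_{\mathfrak p}$. The same splitting argument, applied to a primitive generator of the line $Ee$, shows that $L_{\mathfrak p}$ is unimodular.

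Primes containing $\Delta$ do not contain $f$. So $\det L/\Delta$ is a unit at every height one prime, and $\det L=\pm\Delta$. Both linking forms are therefore killed by $\Delta$ and take values in $\Delta^{-1}\Lambda/\Lambda$. They are unchanged by inverting $f$, so they are isometric.

The space $M\otimes E$ is the sum of $W$ and a hyperbolic plane. Thus the signatures of $M$ and $L$ agree at all but finitely many $\omega\in S^1$. Both forms are nonsingular at $1$, so the signatures agree there too. Finally, if $e(1)$ is primitive, we can choose $f\equiv1\pmod{z\Delta}$ and evaluate the splitting at $t=1$. ∎

Sections 3–6 prove the following theorem.

**Theorem 2.3.** *A lattice of rank $N\ge3$ satisfying (I) and (II) contains a nonzero isotropic vector that is regular modulo $\Delta$.*

**Proof of (b)⇔(c) in Theorem A, assuming Theorem 2.3.** Suppose (b) holds. The inequalities follow from (K3). Since $\Delta\det B^{-1}=(-1)^s$, the form $\varphi_n$ represents $(-1)^s$.

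Suppose (c) holds. Then $\mathcal F_n=\Lambda$ by Lemma 2.1. By adding blocks $(\pm1)$ to any presentation, we obtain a presentation $A$ with $A(1)$ of inertia $(r+j,s+j)$ for some $j\ge0$.

If $j\ge1$, then (I) holds by (K3). If $j\ge2$, then $I_3=\mathcal F_{n+2j-3}=\Lambda$, so (II) holds trivially. If $j=1$, then (II) holds by Lemma 2.1. So Theorem 2.3 and Lemma 2.2 let us lower $j$ by one whenever $j\ge1$. We reach $j=0$. ∎

## 3. Local isotropic vectors

We need two forms of Hensel's lemma.

**Lemma 3.1.** *Let $R'$ be a $J$-adically complete $R$-algebra, and suppose $\theta\in\Lambda_{R'}$ has trace $1$. If $M_{R'}$ contains a regular vector $w$ with $q(w)\in J$, then it contains a hyperbolic pair.*

*Proof.* Choose $y$ with $h(y,w)=\theta$. The polynomial $q(w+\rho y)=q(w)+\rho+\rho^2q(y)$ has a root $\rho\in J$. Then $e_1=w+\rho y$ is regular and isotropic. Choose $y'$ with $h(y',e_1)=1$, and put $e_2=y'-\theta q(y')e_1$. ∎

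One of $1/2$ and $(1-t)^{-1}$ serves as $\theta$ at every maximal ideal of $R$ except $\mathfrak n=(2,z)$. To treat $\mathfrak n$, define
$$\tau(f)=\operatorname{Tr}((1-t)f)/z.$$
On the $R$-basis $1,\ 1+t^{-1}$ of $\Lambda$, this map takes the values $1,\ 0$. So $\tau:\Lambda\to R$ is $R$-linear, and $\tau(f)\equiv f(1)\pmod{\mathfrak n}$. Hats will denote completions.

**Lemma 3.2.** *Let $u,v\in M$. Suppose that, at $t=1$, the value $q(v)$ is zero, $h(u,v)$ is odd, and $q(u)$ is even. Then*
$$q(v+\rho(1-t)u)/z=q(v)/z+\rho\,\tau(h(u,v))+\rho^2q(u)\in R[\rho]$$
*has a root in $\hat R_{\mathfrak n}$.*

*Proof.* Modulo $\mathfrak n$ this polynomial has degree one. Apply Hensel's lemma. ∎

From now until the end of Section 6, $M$ has rank $N\ge3$ and satisfies (I) and (II). We fix $\xi$ as in (II).

**Lemma 3.3.** *For every maximal ideal $\mathfrak m\subset R$, the module $M_{\hat R_{\mathfrak m}}$ contains a regular isotropic vector. If $\mathfrak m\ne\mathfrak n$, it contains a hyperbolic pair $e_1,e_2$, with orthogonal complement $M'$, such that*
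$$h(M',M')\subset I_3\Lambda_{\hat R_{\mathfrak m}},\qquad \xi=\kappa\,e_1\wedge e_2+(\text{terms involving }M'),\qquad\kappa\equiv1\pmod{I_3}.$$

*Proof.* First let $\mathfrak m=\mathfrak n$. The unimodular $\mathbb Z$-lattice $M(1)$ is indefinite. If it is even, take a primitive isotropic vector $v$ and any $u$ pairing to $1$ with it. If it is odd, it is diagonal. Choose distinct orthogonal basis vectors $a,b,c$ with $a,b$ of opposite signs, and put $v=a+b$, $u=a+c$. In both cases, lift $u,v$ to $M$ and apply Lemma 3.2.

Now let $\mathfrak m\ne\mathfrak n$, and let $k$ be the reduced quotient of $\Lambda/\mathfrak m\Lambda$. Either $k$ is an étale quadratic algebra over a finite field, or $k=\mathbb F_p$ with $p$ odd and trivial involution. By (II), the nondegenerate quotient of $h$ over $k$ has rank at least three, or has rank two and determinant $-1$. In either case it contains a hyperbolic pair. Lemma 3.1 gives a hyperbolic pair $e_1,e_2$ over $\hat R_{\mathfrak m}$.

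Each entry of a Gram matrix of $M'$ is, up to sign, a $3\times3$ minor of a Gram matrix of $M_{\hat R_{\mathfrak m}}$. This gives the first inclusion. By (II), it follows that $\kappa\bar\kappa\equiv1\pmod{I_3}$. If $I_3$ generates the unit ideal at $\mathfrak m$, we are done.

Otherwise, every element $\lambda=c+\kappa\bar c$ satisfies $\kappa\bar\lambda\equiv\lambda\pmod{I_3}$. We can choose $c$ so that $\lambda$ is a unit:

* If $k$ is a field with nontrivial involution, the map $c\mapsto c+\kappa\bar c$ is nonzero on $k$.
* If $k$ is a product of two fields, let $c$ lift $(1,0)$.
* If $k=\mathbb F_p$, then $\kappa=\pm1$ in $k$. Interchange $e_1,e_2$ if necessary so that $\kappa=1$ in $k$, and take $c=1$.

Now replace the pair by $\lambda e_1,\ \bar\lambda^{-1}e_2$. ∎

**Lemma 3.4.** *Let $P\in\mathbb Q[x]$ be irreducible and $k=\mathbb Q[x]/(P)$. Then $q$ has a zero in $M_k$ outside its radical.*

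*Proof.* By the Hasse–Minkowski theorem, it suffices to prove this over each completion $k_v$.

If $v$ is finite and $x$ is integral at $v$, then $R\to k_v$ factors through some $\hat R_{\mathfrak m}$, and Lemma 3.3 applies. If $v$ is real and $x\in[-2,2]$, then $q$ takes both signs by (I).

In all other cases $t^2-xt+1$ has distinct roots in $k_v$, so $\Lambda_{k_v}\cong k_v\times k_v$. The two idempotents express every vector as a sum of two isotropic vectors. By (II), $h$ is nonzero over $k_v$. So some isotropic vector lies outside the radical. ∎

Let $F_P$ be the completion of $F$ at $P$, and put $\mathbb Q_\infty=\mathbb R$.

**Lemma 3.5.** *The form $q$ is isotropic over every $F_P$, and over $\mathbb Q_p(x)$ for every $p\le\infty$.*

*Proof.* For $F_P$, use Lemma 3.4 and Hensel's lemma.

By (I), $q$ is indefinite for $x\in(-2,2)$. For almost all other real $x$ it is indefinite because it is a multiple of $\operatorname{diag}(1,-D)$. By Witt's theorem [Wi], a form of dimension at least three over $\mathbb R(x)$ that is indefinite at almost all real points is isotropic.

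For finite $p$ we use the patching theorem of Harbater, Hartmann and Krashen ([HHK1, Theorem 3.7], [HHK2, Proposition 5.8 and Section 9]). Let a connected rational linear algebraic group over $\mathbb Q_p(x)$ act on a variety, transitively on its points over every extension field. The theorem says that the variety has a rational point if it has a point over the fraction field of the complete local ring of $\mathbb P^1_{\mathbb Z_p}$ at every point of the special fibre. There is no restriction on $p$. We apply this to $SO(q)$ acting on the projective quadric $q=0$.

At closed points other than $x=\infty$, use Lemma 3.3. At $x=\infty$, the polynomial $t^2-xt+1$ splits by Hensel's lemma, so $q$ is hyperbolic. At the generic point, the reduction of $q$ has nondegenerate polar form, because $\Delta\not\equiv0\pmod p$ and $\mathbb F_p(t)/\mathbb F_p(x)$ is separable. It has at least six variables over the $C_2$ field $\mathbb F_p(x)$. So it has a nontrivial zero, which lifts by Hensel's lemma. ∎

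## 4. A Hasse principle over $\mathbb Q(t)$

**Proposition 4.1.** *Let $q(v)=h(v,v)$, where $h$ is a nondegenerate hermitian form of rank $N\ge3$ over $E$. If $q$ is isotropic over every $F_P$ and over $\mathbb Q_p(x)$ for every $p\le\infty$, then $q$ is isotropic over $F$.*

As in the classical proof of the Hasse–Minkowski theorem, we look for a common value of two subforms. We also use an auxiliary completely split prime, a device familiar from the fibration method. Recall that the zeros of a nondegenerate isotropic quadratic form of dimension at least three over an infinite field are Zariski dense in its cone, which is geometrically irreducible.

*Proof.* **Step 1: set-up.** After scaling, $h=\operatorname{diag}(1,-a,-a_3,\dots,-a_N)$ with entries in $\mathbb Q[x]$. Using the basis $1,\delta$ of $E/F$, write
$$q(u,v)=q_1(u)-q_2(v),\qquad q_1=\operatorname{diag}(1,-D,-a,aD),$$
with $u\in F^4$ and $v\in F^{2N-4}$. Let $\pi(u,v)=u$. Let $G\in\mathbb Q[x]$ be the product of the distinct monic irreducible factors of $Daa_3\cdots a_N$.

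For each $P\mid G$, choose an integral zero $w_P=(u_P,v_P)$ of $q$ over $F_P$ with $q_2(v_P)\ne0$. Let $n_P$ be the valuation of $q_2(v_P)$, and put $G_0=\prod P^{n_P}$. Fix $k>\max n_P$. Choose a polynomial vector $v_0$ over $\mathbb Q$ with $v_0\equiv v_P\pmod{P^k}$ for all $P\mid G$.

For a field $L\supset\mathbb Q$, call $v$ *allowed over $L$* if $v=v_0+G^ky$ with $y\in L[x]^{2N-4}$. For such $v$,
$$q_2(v)=G_0f_v,\qquad f_v\equiv f_{v_0}\pmod G,\qquad\gcd(f_v,G)=1.$$
Call an allowed $v$ *good over $L$* if, for every root $\alpha$ of $f_v$, the quaternion algebra $(D(\alpha),a(\alpha))$ splits over $L(\alpha)$. Equivalently, $q_1$ specialized at $x=\alpha$ is isotropic over $L(\alpha)$.

**Step 2: there is a good vector over each $L=\mathbb Q_p$, $p\le\infty$.** By Zariski density, there is a primitive isotropic $e\in L[x]^{2N}$ such that $\pi(e)\ne0$, and such that $\langle e,w_P\rangle\ne0$ in the completion of $L(x)$ at each prime above each $P\mid G$. Let $j$ bound the valuations of these elements.

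Choose a polynomial vector $w_0$ with $w_0\equiv w_P\pmod{P^{k+j}}$ for all $P\mid G$. For $c\in L^{2N}$, put
$$w=w_0+G^{k+j}c,\qquad w'=\langle e,w\rangle w-q(w)e.$$
Then $q(w')=0$.

We claim that, for general $c$, the vector $\pi(w')$ does not vanish at any $\alpha\in\bar L$ with $G(\alpha)\ne0$. For such an $\alpha$, the map $c\mapsto w(\alpha)$ is an affine isomorphism, $e(\alpha)\ne0$, and $q$ is nondegenerate at $\alpha$.

Suppose $\pi(e)(\alpha)\ne0$. If $\pi(w')(\alpha)=0$, then either $\pi(w)(\alpha)$ is a multiple of $\pi(e)(\alpha)$, or both $\langle e,w\rangle$ and $q(w)$ vanish at $\alpha$. Each alternative has codimension at least two in $c$. For the finitely many $\alpha$ with $\pi(e)(\alpha)=0$, the vanishing of $\pi(w')(\alpha)$ has codimension at least one. So the bad pairs $(\alpha,c)$ form a set of dimension less than $2N$. This proves the claim. Fix such a $c$.

Write $\langle e,w\rangle=G_1\beta$ with $G_1\mid G^j$ and $\gcd(\beta,G)=1$. Since $G^{k+j}\mid q(w)$, the vector $w''=w'/G_1$ is polynomial, and $w''\equiv\beta w\pmod{G^k}$. Choose $\gamma\in L[x]$ with $\gamma\beta\equiv1\pmod{G^k}$. Multiply $w''$ by the scalar $\gamma+\delta G^k$, and let $v$ be the second component of the result. Then $v$ is allowed, and
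$$q_2(v)=(\gamma^2-DG^{2k})\,q_1(\pi(w'')).$$
At a root $\alpha$ of $f_v$ we have $G(\alpha)\ne0$. So either $D(\alpha)$ is a square in $L(\alpha)$, or $\pi(w'')(\alpha)$ is a nontrivial zero of $q_1$. Hence $v$ is good.

**Step 3: over $\mathbb Q_p$, goodness is an open condition on vectors $y$ of bounded degree.** After a small perturbation, each root $\alpha'$ of the new polynomial is either very large or close to a root $\alpha$ of the old one. In the first case $D(\alpha')=\alpha'^2-4$ is a square in $\mathbb Q_p(\alpha')$.

In the second case $\mathbb Q_p(\alpha)\subset\mathbb Q_p(\alpha')$. This is Krasner's lemma for finite $p$, and is clear for $p=\infty$. The ratios $D(\alpha')/D(\alpha)$ and $a(\alpha')/a(\alpha)$ are close to $1$, hence are squares in $\mathbb Q_p(\alpha')$. In both cases the algebra splits.

**Step 4: there is a good vector over $\mathbb Q$.** Choose a finite set $S\ni2,\infty$ of places such that, for $p\notin S$:

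* $a,a_i,v_0,G,G_0,G^{k-1}/G_0$ and $f_{v_0}$ have $p$-integral coefficients;
* $Da$ divides a power of $G$ in $\mathbb Z_p[x]$;
* $f_{v_0}$ and $G$ generate the unit ideal of $\mathbb Z_p[x]$.

If $p\notin S$ and $y$ is $p$-integral, then $v=v_0+G^ky$ is good over $\mathbb Q_p$. Indeed, at an integral root $\alpha$ of $f_v$, the element $G(\alpha)$ is a unit. Hence $D(\alpha)$ and $a(\alpha)$ are units, and the algebra splits because $p$ is odd. At a nonintegral root, $D(\alpha)$ is a square.

By Tsen's theorem, $(D,a)$ splits over $k'(x)$ for some number field $k'$. Choose a prime $p_0\notin S$ that splits completely in $k'$. Then $(D,a)$ splits over $\mathbb Q_{p_0}(x)$, so every allowed vector is good over $\mathbb Q_{p_0}$.

The rational numbers that are integral outside $S\cup\{p_0\}$ are dense in $\prod_{p\in S}\mathbb Q_p$. By Steps 2 and 3, we can choose $y$ with such coefficients so that $v$ is good over $\mathbb Q_p$ for all $p\in S$. It is then good at every place. By the Hasse principle for quaternion algebras over the number fields $\mathbb Q(\alpha)$, it is good over $\mathbb Q$.

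**Step 5: conclusion.** Put $g=q_2(v)\ne0$ for this $v$. Since $q_1$ is a Pfister form, $\psi=q_1\perp(-g)q_1$ is hyperbolic over a field exactly when $q_1$ represents $g$ there.

If $P\mid G$, then $g/q_1(u_P)\equiv1\pmod P$ is a square in $F_P$. If $P\mid f_v$, then $q_1$ is isotropic over $F_P$, by goodness and Hensel's lemma. In both cases $\psi$ is hyperbolic over $F_P$. At every other $P$, its diagonal entries are units.

Thus all second residues of $\psi$ vanish. By Milnor's exact sequence [La, Chapter IX, Theorem 3.1], its Witt class comes from $W(\mathbb Q)$. Over $\mathbb Q((1/x))$ the element $D$ is a square, so $\psi$ is hyperbolic there. The map $W(\mathbb Q)\to W(\mathbb Q((1/x)))$ is injective, so $\psi$ is hyperbolic over $F$. Hence $q_1$ represents $q_2(v)$, and $q$ is isotropic. ∎

By Lemma 3.5 and Proposition 4.1, our lattice $M$ contains a nonzero isotropic vector. This proves Theorem 2.3 when $\Delta=1$. In the next two sections assume $\Delta\ne1$, and let $d\in R$ be the product of the distinct irreducible factors of $\Delta$.

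## 5. An isotropic vector along $\Delta=0$

**Proposition 5.1.** *The module $M/dM$ contains a regular isotropic vector.*

*Proof.* Let $O=R/dR$. Since $d$ is primitive and squarefree, $O$ embeds in a product of number fields $k=O\otimes\mathbb Q=\prod k_i$. It has finite index in its normalization.

Let $\mathbb A$ be the restricted product of the completions of the $k_i$ at the finite places where $x$ is integral. Then
$$\hat O=\prod_{\mathfrak m\ni d}\hat R_{\mathfrak m}/d\hat R_{\mathfrak m}$$
is a compact open subring of $\mathbb A$, and $k\cap\hat O=O$. The ideal $\mathfrak n$ does not occur in this product.

Since $\Delta(\pm1)\ne0$, each $\Lambda_{k_i}$ is an étale quadratic $k_i$-algebra. Write $M_{k_i}=W_i\oplus Z_i$, where $Z_i$ is the radical and $W_i$ is nondegenerate. By (II), $W_i$ has rank at least two. If its rank is two, then $I_3$ maps to zero in $\Lambda_{k_i}$, and $\xi$ projects to a generator $\xi_i$ of $\bigwedge^2W_i$ with $h(\xi_i,\xi_i)=-1$.

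For a field $L\supset k_i$, let $X_i(L)$ be the set of vectors in $M_L$ whose projection to $W_i\otimes L$ is the first member of a hyperbolic pair $e_1,e_2$. When $W_i$ has rank two, we require in addition that $e_1\wedge e_2=\xi_i$. Let $\Gamma_i=SU(W_i)\times Z_i$, with $Z_i$ acting by translations. This action preserves $h$ and the sets $X_i(L)$.

*The group $\Gamma_i(L)$ is transitive on $X_i(L)$.* Any two hyperbolic pairs in $W_i\otimes L$ are related by an isometry, by Witt's theorem. (If $\Lambda_L$ is split, use that nondegenerate forms are classified by rank.) In rank at least three, we can correct the determinant on the orthogonal complement of the pair. In rank two, the condition on $e_1\wedge e_2$ forces determinant one.

*The set $X_i(k_i)$ is nonempty.* The space $W_i$ contains a hyperbolic pair. This follows from Lemma 3.4 if $\Lambda_{k_i}$ is a field, and is clear if it is split. In rank two, $\xi_i=\kappa\,e_1\wedge e_2$ with $\kappa\bar\kappa=1$. Write $\kappa=\lambda/\bar\lambda$ by Hilbert's Theorem 90, and use the pair $\lambda e_1,\ \bar\lambda^{-1}e_2$.

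Choose $w_0\in\prod X_i(k_i)\subset M_k$. It is integral and regular at all but finitely many $\mathfrak m\ni d$. At each remaining $\mathfrak m$, Lemma 3.3 provides an integral regular vector $e_1$. Its image in $M_{(k_i)_v}$ lies in $X_i((k_i)_v)$ for every place $v$ above $\mathfrak m$. Put $\Gamma=\prod\Gamma_i$. By transitivity, there is $g\in\Gamma(\mathbb A)$ such that $gw_0$ is a regular vector of $M_{\hat O}$.

The stabilizer $\Gamma_0\subset\Gamma(\mathbb A)$ of the compact open set $M_{\hat O}$ is an open subgroup. It preserves regularity, because it preserves $h$. Each $SU(W_i)$ is simply connected, absolutely almost simple, and isotropic over $k_i$. By strong approximation for such groups [PR, Theorem 7.12] and for vector groups, $\Gamma(k)$ is dense in $\Gamma(\mathbb A)$.

Choose $\gamma\in\Gamma(k)\cap\Gamma_0g$. Then $\gamma w_0$ lies in $M_k\cap M_{\hat O}=M/dM$. It is isotropic, and it is regular at every maximal ideal. ∎

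## 6. Proof of Theorem 2.3

We have an isotropic vector in $M$, and a regular isotropic vector modulo $d$. We use the first to correct the second. The point is that, for general $b$, the ideal $\operatorname{Tr}(b\Lambda)$ vanishes only in codimension two.

Let $\hat R$ be the $d$-adic completion of $R$. Put $\hat\Lambda=\Lambda_{\hat R}$, $\hat M=M_{\hat R}$, and $T=\hat R[1/d]$. Since $d(1)=\pm1$, the element $\theta=(1-t)^{-1}$ lies in $\hat\Lambda$. It has trace one. Proposition 5.1 and Lemma 3.1 give a hyperbolic pair in $\hat M$, so
$$\hat M=(\hat\Lambda e_1\oplus\hat\Lambda e_2)\perp M'.$$
Here $M'$ is projective of rank $N-2\ge1$, and it becomes unimodular over $T$.

The ring $\hat R$ is Noetherian of dimension two, is flat over $R$, and has $d$ in its Jacobson radical. This has three consequences.

1. The ring $\Lambda_T$ has dimension at most one. So an element outside its minimal primes lies in only finitely many primes.
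2. The minimal primes of $\Lambda_T$ meet $\Lambda$ in zero.
3. The elements $d^i-d^j$, for $i\ne j$, are units of $T$. So the powers of $d$ are distinct modulo every prime of $\Lambda_T$.

By (3) and induction on the number of variables, we get an *avoidance principle*. Given finitely many primes $\mathfrak P_i$ of $\Lambda_T$, and polynomials $f_i$ over $\Lambda_T$ that are nonzero modulo $\mathfrak P_i$, there is a point with coordinates in $\hat R$ at which $f_i\notin\mathfrak P_i$ for all $i$.

**Claim.** *There are an isotropic $e_0\in M$ and a regular isotropic $\hat w\in\hat M$ such that the ideal $\operatorname{Tr}(h(\hat w,e_0)\hat\Lambda)\subset\hat R$ contains a power of $d$.*

*Proof of the claim.* By (2), for each minimal prime $\mathfrak P$ of $\Lambda_T$, the condition $h(v,e_2)\in\mathfrak P$ defines a proper $E$-subspace of $M\otimes E$. By Section 4 and Zariski density, there is an isotropic $e_0\in M$ outside all these subspaces.

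Divide $e_0$ by the greatest common divisor of its coordinates. The ideal they generate then has finite index in $\Lambda$, so it contains some $d^i-d^j$ with $i\neq j$. Thus $e_0$ is nonzero modulo every prime of $\Lambda_T$. Write
$$e_0=\alpha e_1+\beta e_2+m,\qquad m\in M'.$$
Then $\alpha$ and $\bar\alpha$ lie in no minimal prime, and $\operatorname{Tr}(\alpha\bar\beta)=-q(m)$.

For $u\in M'$ and $\rho\in\hat R$, the vector
$$w(u,\rho)=e_1+u+(\rho\delta-\theta q(u))e_2$$
is regular and isotropic. We compute
$$b(u,\rho):=h(w(u,\rho),e_0)=\bar\beta+h(u,m)-\theta\bar\alpha q(u)+\rho\delta\bar\alpha,$$
$$\operatorname{Tr}(\alpha\,b(u,\rho))=-q(m-\alpha u).\tag{2}$$

Regard these expressions as polynomials in the coefficients of $u$ with respect to a finite set of $\hat R$-generators of $M'$. The polynomial $q(u)$ is nonzero modulo every prime of $\Lambda_T$, because $M'$ is unimodular of positive rank over $T$ and $\operatorname{Tr}\theta=1$. Hence $q(m-\alpha u)$ is nonzero modulo every minimal prime.

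The polynomial $b(u,0)$ is nonzero modulo every prime $\mathfrak P$. Otherwise its three homogeneous parts would vanish. Then $\beta$, $m$ and $\alpha$, and hence $e_0$, would vanish modulo $\bar{\mathfrak P}$.

By avoidance, choose $u$ such that $q(m-\alpha u)$ lies in no minimal prime, and $b(u,0)$ lies in none of the finitely many primes containing $\delta\bar\alpha$. Now $b(u,\rho)$ is a nonzero polynomial in $\rho$ modulo every prime. Choose $\rho$ such that $b=b(u,\rho)$ lies in none of the finitely many primes containing $q(m-\alpha u)$.

This last set of primes is invariant under the involution. So $b\bar b$ and $q(m-\alpha u)$ generate the unit ideal of $T$. Both lie in $\operatorname{Tr}(b\hat\Lambda)$, by equation (2) and the identity $b\bar b=\operatorname{Tr}(\theta\bar bb)$. Take $\hat w=w(u,\rho)$. This proves the claim.

Write $d^k=\operatorname{Tr}(\hat c\,h(\hat w,e_0))$ with $\hat c\in\hat\Lambda$. Choose $w\in M$ and $c\in\Lambda$ congruent to $\hat w$ and $\hat c$ modulo $d^{k+1}$. Then
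$$\operatorname{Tr}(c\,h(w,e_0))=d^kf,\qquad q(w)=d^{k+1}g,$$
with $f,g\in R$ and $f\equiv1\pmod d$. Put
$$e=fw-dg\bar c\,e_0\in M.$$
Then
$$q(e)=f^2d^{k+1}g-fdg\cdot d^kf=0.$$
Also $e\equiv\hat w\pmod d$. So $e$ is regular modulo $d$, and hence modulo $\Delta$. In particular $e\ne0$. ∎

## 7. Diagonalizing at $t=1$

By (K1), the next proposition gives (a)⇔(b) and completes the proof of Theorem A. The signature zero case is in [FL]. The argument is a version of Kneser's neighbour construction, and it covers definite forms as well.

**Proposition 7.1.** *Let $L$ be a lattice of rank $n\ge1$ such that $L(1)$ has inertia $(r,s)$. Then there is a lattice $L'$ with the same linking form and with $L'(1)\cong I_{r,s}$.*

*Proof.* Let $M=L\perp\operatorname{diag}(1,-1)$, and let $e_0$ be the sum of the two new basis vectors. It is regular and isotropic.

The lattice $M(1)$ is odd, indefinite and unimodular, so it is isometric to $I_{r+1,s+1}$. Fix a diagonal basis. If $a_+,a_-$ are basis vectors of opposite signs, then $\epsilon=\pm(a_++a_-)$ is primitive and isotropic, and $\epsilon^\perp/\mathbb Z\epsilon\cong I_{r,s}$. By Lemma 2.2, it suffices to lift one such $\epsilon$ to an isotropic vector of $M$ that is regular modulo $\Delta$.

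Let $k$ be the product of $e_0(1)$ and $\epsilon$ in $M(1)$. We distinguish two cases.

*Case 1: the coordinates of $e_0(1)$ do not all have the same parity.* Choose $\epsilon$ with $k$ odd, and put
$$a=1,\qquad b=\tfrac{k-1}2\Delta.$$

*Case 2: they all have the same parity.* They are all odd, since $e_0(1)$ is primitive. So $k$ is even. Choose the sign of $\epsilon$ so that $k\ne2$, and put
$$a=1+(1+z)\Delta,\qquad b=\tfrac{k-2}2\Delta.$$

In both cases, $\beta=a+b(1+t^{-1})$ satisfies $\beta(1)=k$ and $\beta\equiv1\pmod\Delta$. Since $e_0$ is regular, there is $v\in M$ with $v(1)=\epsilon$ and $h(e_0,v)=\beta$. Write $q(v)=zg$ with $g\in R$. The ideal $J=\tau(\beta\Lambda)\subset R$ contains
$$\tau(\beta)=a\qquad\text{and}\qquad\tau((1-t^{-1})\beta)=2a+b(2+x).$$

We claim that $v$ can be chosen so that $g\in JR_{\mathfrak m}$ for every maximal ideal $\mathfrak m\ni z\Delta$. In Case 1 we have $J=R$, so there is nothing to prove.

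In Case 2, the only such $\mathfrak m$ containing $a$ is $\mathfrak n$. The element $a$ is nonconstant modulo $2$, and $a(-1)=1+5\Delta(-1)\ne0$. So it is divisible by neither $2$ nor $2+x$. In the two-dimensional regular local ring $R_{\mathfrak n}$, it is therefore coprime to $b(2+x)$. Hence $JR_{\mathfrak n}$ contains a power of $\mathfrak n$.

Let $a'$ be a third basis vector of $M(1)$. There is a combination of $a_+$ and $a'$, with both coefficients odd, that is orthogonal to $e_0(1)$. It has even square and odd product with $\epsilon$. Lift it to $u\in M$ with $h(u,e_0)=0$. Replacing $v$ by $v+\rho(1-t)u$, with $\rho\in R$, changes neither $v(1)$ nor $\beta$. By Lemma 3.2, a suitable $\rho$ puts $g$ in any prescribed power of $\mathfrak n$. This proves the claim.

Consequently there are $f\in R$ and $c\in\Lambda$ with $f\equiv1\pmod{z\Delta}$ and $fg=\tau(c\beta)$. Put $e=fv-(1-t)ce_0$. Then
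$$q(e)=fz\,(fg-\tau(c\beta))=0,\qquad e(1)=\epsilon,\qquad h(e_0,e)=f\beta\equiv1\pmod\Delta.$$
So $e$ is the required lift. ∎

## 8. Consequences

**Proof of Theorem B.** By Lemma 2.1, $\varphi_n$ does not represent $\pm1$ when $n<m_0$. It represents both signs when $n>m_0$. Parts (1) and (2) now follow from Theorem A and (K2).

For (3), the numbers $\mu_\pm$ are computable by arithmetic with algebraic numbers, and $m_0$ is computable from the Fitting ideals. It remains to decide whether $\varphi_n$ represents $\varepsilon=\pm1$ when $n=m_0$.

Put $O=\Lambda/\mathcal F_{n-1}$ and $Q=\bigwedge^nH$. Locally on $\operatorname{Spec}O$, the module $H$ has $n$ generators, and the coefficients of their relations generate $\mathcal F_{n-1}$. Elsewhere it has fewer generators. So $Q$ is an invertible $O$-module.

The element $\theta=(1-t)^{-1}\in O$ has trace one. If $\varphi_n(\zeta,\zeta)=\varepsilon(1+\nu)$ with $\nu$ nilpotent, then replacing $\zeta$ by $(1-\theta\nu)\zeta$ replaces $\nu$ by a multiple of $\nu^2$. We may therefore pass to the reduced quotient of $O$.

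Now $O$ has finite index in its normalization $\tilde O$, which is a finite product of finite fields and rings of $S$-integers in number fields. Likewise $Q$ has finite index, say $c$, in $\tilde Q=Q\otimes\tilde O$. Any solution $\zeta\in\tilde Q$ generates $\tilde Q$.

The standard algorithms for class groups and $S$-units [Co] decide whether $\tilde Q$ is free, and find a generator and the group $\tilde O^\times$. The equation then becomes a linear equation in this finitely generated abelian group. If it is solvable, its solutions form an orbit $U\zeta_0$, where $U=\{u\in\tilde O:u\bar u=1\}$, and we can compute $\zeta_0$ and generators of $U$. Whether this orbit meets $Q$ can be checked in the finite module $\tilde Q/c\tilde Q$. ∎

**Proof of Theorem C.** At a simple root $\omega\in S^1$ of $\Delta$, exactly one eigenvalue of a presentation matrix vanishes, and it changes sign. So $\eta_\omega=1$, and the one-sided limits of the signature are $\sigma_\omega\pm1$. Hence $\max(\mu_+,\mu_-)=\hat\sigma/2$. If $\hat\sigma>m_0$, Theorem B gives $g_{\mathbb Z}=\hat\sigma/2$. Since $\hat\sigma/2\le g_{\rm top}\le g_{\mathbb Z}$, the first assertion follows.

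The group of $T_{p,q}$ has a presentation with two generators, so $m_0=1$. Up to a unit, its Alexander polynomial is
$$\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)}.$$
Its roots are simple and lie on $S^1$. The signature jumps at each of them, so $\hat\sigma\ge2>m_0$. Thus $g_{\rm top}(T_{p,q})=\hat\sigma(T_{p,q})/2$.

By [Li], for generic $y\in(0,1)$, the signature at $e^{2\pi iy}$ is, up to sign,
$$2\,\#\Big\{(i,j):0<i<p,\ 0<j<q,\ y<\tfrac ip+\tfrac jq<y+1\Big\}-(p-1)(q-1).$$
The corresponding strip in the unit square has area $\frac12+y(1-y)$. So this number equals $2y(1-y)pq+O(p+q)$, uniformly in $y$. Hence $\hat\sigma(T_{p,q})=pq/2+O(p+q)$, and $\ell=1/2$. ∎

**Corollary 8.1.** *The algebraic unknotting number is not invariant under mutation.*

*Proof.* We use the ideal class invariant of Fox and Smythe [FS]. We also use the fact that $K\#K$ and $K\#K^r$ are mutants, where $K^r$ is the reverse of $K$ (see [Ke]).

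Let $K$ have Seifert matrix $V=\begin{pmatrix}5&2\\1&11\end{pmatrix}$, so that $\Delta_K=53t-105+53t^{-1}$. With $\gamma=(1-t)^{-1}$,
$$O=\Lambda/(\Delta_K)=\mathbb Z[\gamma][1/53],\qquad\gamma^2-\gamma+53=0.$$
Here $\mathbb Z[\gamma]$ is the ring of integers of $\mathbb Q(\sqrt{-211})$. The presentation matrix $tV-V^T$ identifies the Alexander module, up to conjugation, with the prime ideal $I=(5,t-2)$ above the split prime $5$.

The only elements of $\mathbb Z[\gamma]$ of norm $25$ are $\pm5$, and the primes above $53$ are principal. Hence $I^2$ is not principal in $O$.

The Blanchfield pairing on $I$ has the form $c\,\bar ab/\Delta_K$, with $c\in\mathbb Q$ and $cI\bar I=O$. Reversing $K$ replaces $t$ by $t^{-1}$. It therefore replaces $I$ by $\bar I$ and leaves $c$ unchanged.

Since $V+V^T$ is definite, both $K\#K$ and $K\#K^r$ have $\{\mu_+,\mu_-\}=\{2,0\}$. Both have $m_0=2$ and $\mathcal F_1=(\Delta_K)$. By Theorem B, each has $u_a=2$ if $\varphi_2$ represents $1$, and $u_a=3$ otherwise.

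For $K\#K$, the module $\bigwedge^2H\cong I^2$ is not free, so $\varphi_2$ represents no unit. For $K\#K^r$, we have $\bigwedge^2H\cong I\bar I=c^{-1}O$ and $\varphi_2(\zeta,\zeta)=c^2\zeta\bar\zeta$. This takes the value $1$ at $\zeta=c^{-1}$. Therefore $u_a(K\#K)=3$ and $u_a(K\#K^r)=2$. ∎

## References

* [BBL] S. Baader, I. Banfield, L. Lewark, *Untwisting 3-strand torus knots*, Bull. Lond. Math. Soc. 52 (2020), 429–436.
* [BFLL] S. Baader, P. Feller, L. Lewark, L. Liechti, *On the topological 4-genus of torus knots*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1509.07634.
* [BF1] M. Borodzik, S. Friedl, *The unknotting number and classical invariants, I*, Algebr. Geom. Topol. 15 (2015), 85–135; arXiv:1203.3225.
* [BF2] M. Borodzik, S. Friedl, *On the algebraic unknotting number*, Trans. London Math. Soc. 1 (2014), 57–84.
* [BP] M. Borodzik, W. Politarczyk, *Norm groups of orders and the algebraic unknotting number*, arXiv:2611.34200.
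* [Co] H. Cohen, *Advanced Topics in Computational Number Theory*, Springer, 2000.
* [FL] P. Feller, L. Lewark, *Balanced algebraic unknotting, linking forms and surfaces in three- and four-space*, J. Differential Geom. 127 (2024); arXiv:1905.08305.
* [Fo] M. Fogel, *Knots with algebraic unknotting number one*, Pacific J. Math. 163 (1994).
* [FS] R. H. Fox, N. Smythe, *An ideal class invariant of knots*, Proc. Amer. Math. Soc. 15 (1964).
* [HHK1] D. Harbater, J. Hartmann, D. Krashen, *Applications of patching to quadratic forms and central simple algebras*, Invent. Math. 178 (2009).
* [HHK2] D. Harbater, J. Hartmann, D. Krashen, *Local-global principles for torsors over arithmetic curves*, Amer. J. Math. 137 (2015), 1559–1612.
* [Ke] C. Kearton, *Mutation of knots*, Proc. Amer. Math. Soc. 105 (1989).
* [La] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, Amer. Math. Soc., 2005.
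* [Li] R. A. Litherland, *Signatures of iterated torus knots*, in: Topology of Low-Dimensional Manifolds, Lecture Notes in Math. 722, Springer, 1979.
* [Mc] D. McCoy, *Null-homologous twisting and the algebraic genus*, arXiv:1908.04043.
* [Ni] V. V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR-Izv. 14 (1980).
* [PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
* [Po] M. Powell, *The four-genus of a link, Levine–Tristram signatures and satellites*, J. Knot Theory Ramifications 26 (2017).
* [Wi] E. Witt, *Theorie der quadratischen Formen in beliebigen Körpern*, J. Reine Angew. Math. 176 (1937).
* [Ya] K. Yanagida, *Blanchfield pairings from the Burau representation and the topological slice genus of positive 3-braid knots*, arXiv:2612.02280.
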